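\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\def\Rr{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Zz{\mathbb{Z}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\na{\nabla}
\def\p{\partial}
\def\ld{\lambda}
\def\om{\omega}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}

\title[Classical solutions of the one-phase Muskat problem]{Global classical solutions of the one-phase Muskat problem for Lipschitz and almost Lipschitz data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-phase Muskat problem for periodic graphs over $\T^d$, $d\ge1$. For Lipschitz data and $d\le 2$, the global solution is known to satisfy the equation almost everywhere, and corners of the free boundary may persist. We prove that in every dimension the solution is classical for all positive times: the time derivative of the graph and the fluid velocity are H\"older continuous up to the free boundary, and the equation holds at every point. For data of slope $L$ the H\"older exponent is of order $L^{-d}$ as $L\to\infty$, and this order is optimal. We also locate the threshold beyond the Lipschitz class. Under a mild growth restriction on a modulus of continuity $\om$, all data with modulus $\om$ give classical solutions if and only if $\int_0^1 s^{d-1}\om(s)^{-d}\,ds=\infty$. For a three dimensional fluid this covers the critical space $H^2(\T^2)$ and excludes the log-Lipschitz class.
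\end{abstract}

\maketitle

\section{Introduction}

The one-phase Muskat problem describes a fluid that moves under gravity in a porous medium, below a dry region. Its free boundary can carry singularities for a positive time, so one has to ask in what sense the law of motion holds. We assume that the fluid occupies $\{(x,z)\in\T^d\times\Rr: z<f(x,t)\}$, where $\T^d=\Rr^d/\Zz^d$, and we normalize the physical constants to one. The velocity $v$ and the pressure $P$ obey Darcy's law,
\[
v=-\na(P+z),\quad \na\cdot v=0\quad\text{in }\{z<f\},\qquad P=0\quad\text{on }\{z=f\},
\]
with $P+z$ bounded. In terms of the Dirichlet-Neumann operator $G(f)$, the kinematic condition reads
\begin{equation}\label{Muskat}
\p_tf=v|_{z=f}\cdot(-\na f,1)=-G(f)f,\qquad f|_{t=0}=f_0.
\end{equation}

Dong, Gancedo and Nguyen proved, for $d=1$ in \cite{DGN1} and for $d=2$ in \cite{DGN2}, that every $f_0\in W^{1,\infty}(\T^d)$ gives a unique global viscosity solution, and that it satisfies \eqref{Muskat} almost everywhere. For $d=2$ they obtain $\p_tf\in L^\infty_tL^{2+\delta_*}_x$, with a small $\delta_*>0$ depending on the slope. Schwab, Tu and Turanova \cite{STT} proved existence, uniqueness and comparison for viscosity solutions with bounded uniformly continuous data in all dimensions. Throughout the paper, \emph{the solution} means this viscosity solution.

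Alazard and Koch \cite{AK} constructed a semi-flow for very rough data by means of an obstacle problem. They proved global regularity for subcritical data and eventual analyticity, and they showed that wide corners are smoothed at once while narrow ones wait. Here a point \emph{waits} if it falls freely, that is, $f(x,t)=f_0(x)-t$. For $d=1$, acute corners can keep their angle for a while \cite{APW}. For the Hele-Shaw flow without gravity, waiting times and corners were studied in \cite{KLV,CK,Sakai}.

As far as we know, all results that give a classical solution exclude waiting points. They assume a small slope or a wide interior cone \cite{CJK1,CJK2,AK}, flatness \cite{CG}, a $C^{1,\mathrm{Dini}}$ boundary \cite{AS}, or a small slope and nondegeneracy \cite{Zhang}. The recent space-time regularity theory of Collins, Kim and Munoz \cite{CKM} assumes an interior ball condition on the initial domain. We show that waiting points do not prevent the solution from being classical.

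We call the solution \emph{classical} if $\p_tf$ exists and is continuous on $\T^d\times(0,\infty)$, the velocity $v$ extends continuously to $\{z\le f(x,t),\ t>0\}$, and the following alternative holds at every $(x,t)$ with $t>0$.
\begin{itemize}
\item Either $f(x,t)>f_0(x)-t$. Then $f$ is $C^1$ near $(x,t)$, it is $C^\infty$ in $x$ there, and \eqref{Muskat} holds.
\item Or $f(x,t)=f_0(x)-t$. Then $\p_tf=-1$ and $v=(0,-1)$ at this point of the surface, so \eqref{Muskat} holds whatever value is assigned to $\na f$.
\end{itemize}

\begin{theo}\label{theo:main}
Let $d\ge1$. There are positive constants $c$, $C$, $L_0$, depending only on $d$, such that the following holds.

(i) Let $f_0\in W^{1,\infty}(\T^d)$, $L=\|\na f_0\|_{L^\infty}$ and $\beta=c(1+L)^{-d}$. Then the solution is classical, and for every $\tau>0$,
\[
\p_tf\in C^\beta\big(\T^d\times[\tau,\infty)\big),\qquad v\in C^\beta\big(\{z\le f(x,t),\ t\ge\tau\}\big),
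\]
with norms depending only on $d$, $L$ and $\tau$.

(ii) If $L\ge L_0$ and $f_0(x)=-L\dist(x,\Zz^d)$, then there is $t_*>0$ at which $\p_tf(0,\cdot)$ is not H\"older continuous with any exponent larger than $CL^{-d}$.
\end{theo}

For $d=2$ and positive times, this upgrades the $L^{2+\delta_*}$ bound of \cite{DGN2} to a H\"older bound, and the equation holds everywhere instead of almost everywhere. There is no restriction on the slope.

The exponent degenerates as $L\to\infty$, so it is natural to ask how far beyond the Lipschitz class solutions remain classical. By a \emph{modulus} we mean a concave, continuous, nondecreasing function $\om$ on $[0,\infty)$ with $\om(0)=0$. We say that $f_0$ has modulus $\om$ if $|f_0(x)-f_0(y)|\le\om(|x-y|)$ for all $x,y$.

\begin{theo}\label{theo:modulus}
Let $d\ge1$ and let $\om\not\equiv0$ be a modulus.

(i) Assume that $\om(s)=O(s^a)$ as $s\to0$ for every $a<1$, and that
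\begin{equation}\label{Osgood}
\int_0^1\frac{s^{d-1}}{\om(s)^d}\,ds=\infty.
\end{equation}
Then the solution is classical for every $f_0$ with modulus $\om$.

(ii) Assume that \eqref{Osgood} fails, and let $f_0(x)=-\om(\dist(x,\Zz^d))$. Then $f(0,\cdot)$ is not differentiable at some time $t_*>0$.
\end{theo}

For $d=1$, \eqref{Osgood} is Osgood's condition. For $\om(s)\sim s(\log\frac1s)^a$ it holds exactly when $a\le1/d$. Functions in the critical space $H^2(\T^2)$ have such a modulus with $a=1/2$ \cite{BW}, so they give classical solutions in three dimensions. Log-Lipschitz data in general do not.

Two points are left open. We determine the best exponent in Theorem \ref{theo:main} only up to a dimensional factor. We also do not know whether the growth restriction in Theorem \ref{theo:modulus}(i) can be dropped. Given \eqref{Osgood}, it excludes only moduli that oscillate widely between scales.

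\subsection{Challenges at waiting points and main ideas}
We work in a freely falling frame, where the fluid domain expands and $u=\int_0^tp\,ds$, the time integral of the pressure, solves an obstacle problem. This transform goes back to \cite{Baiocchi,EJ}, and was applied to \eqref{Muskat} in \cite{AK}. The function $w=-\p_zu$ is positive and superharmonic in the fluid, and its source is the measure $dx$ carried by the \emph{initial} surface. The vertical speed of the free boundary is the boundary value of $p/w$, so the maximum principle bounds it. Comparisons of the pressure with derivatives of $u$ originate in Caffarelli's work on the Stefan problem \cite{C78}; see also \cite{CKM}.

We need to show that $p/w$ tends to zero at waiting points. At scale $r$ the initial domain contains a cone of some aperture $\eps$, and the source of $w$ there is at least $(\eps r)^d$. This suggests that $p/w$ decreases by a factor $1-c\eps^d$ at each dyadic scale, which explains both the exponent $L^{-d}$ and condition \eqref{Osgood}. The boundary Harnack principle cannot give this rate, because its constant degenerates with the slope. Moreover, the free boundary may be almost vertical, and the source may be hidden behind a thin dry layer.

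We therefore add to $w$ an infimum of difference quotients of $u$. The new barrier is comparable to $w$, and it has an additional source wherever $u$ is not close to a half-space solution. Where $u$ is close to one, we measure the widest passage through the dry layer. Since the fluid domain is a subgraph, such a passage persists downward, and it carries enough source. This leads to Proposition \ref{prop:gain}, whose constants depend only on the dimension. Of the regularity theory of the obstacle problem, this part uses only Caffarelli's nondegeneracy and directional monotonicity arguments \cite{C98}.

\subsection{Organization of the paper}
Section \ref{section:reformulation} contains the reformulation and the barriers. In Section \ref{section:geometry} we bound the source of the barrier from below. In Section \ref{section:decay} we deduce the decay of the pressure near waiting points. The positive parts of both theorems are proved in Section \ref{section:proof}, and their sharpness in Section \ref{section:sharp}. Appendix \ref{appendix} recalls the regularity theory away from the initial surface.

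\section{Reformulations}\label{section:reformulation}

We write $n=d+1$, $X=(x,z)\in\Rr^n$ and $e=(0,1)$, and we regard periodic functions as functions on $\Rr^d$. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $d$.

Up to the end of Section \ref{section:decay}, $f_0$ is smooth and has modulus $\om$. The solution is then smooth for all time (Proposition \ref{prop:smooth}), but no estimate will depend on this smoothness. By the comparison principle, $f(\cdot,t)$ has modulus $\om$ and takes values in $[\min f_0,\max f_0]$.

For $\sigma>0$ we define $\delta(\sigma)$ and the aperture $\eps(\sigma)$ by
\[
\delta(\sigma)+\om(\delta(\sigma))=\sigma,\qquad \eps(\sigma)=\delta(\sigma)/\sigma\in(0,1].
\]
By concavity, $\eps$ is nondecreasing. If $\om(s)=Ls$, then $\eps\equiv(1+L)^{-1}$. The substitution $\sigma=s+\om(s)$ and an integration by parts show that \eqref{Osgood} is equivalent to
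\begin{equation}\label{Osgood2}
\int_0^1\eps(\sigma)^d\,\frac{d\sigma}\sigma=\infty.
\end{equation}
The growth restriction in Theorem \ref{theo:modulus}(i) gives
\begin{equation}\label{growth}
\eps(\sigma)\ge c(\om,\kappa)\,\sigma^\kappa\qquad\text{for all }\kappa>0,\ \sigma\le1.
\end{equation}

\subsection{The falling frame}
Let $F=f+t$ and $\Omega_t=\{z<F(x,t)\}$. Let $p(x,z,t)=P(x,z-t,t)$ in $\Omega_t$, and $p=0$ outside. Then $p$ is positive and harmonic in $\Omega_t$, with $\min F\le p+z\le\max F$ there. Equation \eqref{Muskat} becomes
\begin{equation}\label{HS}
\p_tF=|\na p|\sqrt{1+|\na F|^2}=\frac{|\na p|^2}{-\p_zp}\quad\text{on }\p\Omega_t,
\end{equation}
that is, $\p_t\chi_{\Omega_t}=\Delta p$. By Hopf's lemma $\Omega_t$ is strictly increasing. The maximum principle gives
\begin{equation}\label{monotone}
\Omega_s+Y\subset\Omega_t\quad\Longrightarrow\quad p(X,s)\le p(X+Y,t)\quad\text{for all }X.
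\end{equation}
Fix $T\ge1$ and $t\in(0,T]$, and set
\[
K=\Omega_0,\quad\Omega=\Omega_t,\quad u=\int_0^tp(\cdot,s)\,ds,\quad \vp=\sqrt{2u},\quad w=-\p_zu .
\]
Let $\mu_s$ be the image of $dx$ under $x\mapsto(x,F(x,s))$. Then
\begin{equation}\label{obstacle}
\{u>0\}=\Omega,\qquad \Delta u=\chi_{\Omega\setminus K},\qquad \Delta w=\mu_t-\mu_0 .
\end{equation}
By \eqref{monotone} we have $t\,p(\cdot,0)\le u\le t\,p(\cdot,t)$ and $w\ge0$. Thus $w$ is positive and superharmonic in $\Omega$.

Since $u\ge0$ and $|\Delta u|\le1$, Harnack's inequality and the gradient estimate in the ball of radius $\vp(X)$ about $X$ give
\begin{equation}\label{Lip}
|\na\vp|\le C_0,\qquad\text{so that}\qquad w\le|\na u|\le C_0\vp\le C_0^2\dist(\cdot,\Rr^n\setminus\Omega),
\end{equation}
with $C_0=C_0(d)\ge1$. The next lemma is the usual nondegeneracy property.

\begin{lemm}\label{lemm:nondeg}
Let $Y\in\Omega$ and $r>0$. There is a path in $B_r(Y)\cap\{\vp>\vp(Y)/2\}$ from $Y$ either to $K$ or to a point where $\vp\ge r/(2n)$.
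\end{lemm}
\begin{proof}
Suppose that the component of this set containing $Y$ does not meet $K$. Then $u(Z)-|Z-Y|^2/(2n)$ is harmonic in it. This function equals $u(Y)$ at $Y$, and it is at most $u(Y)/4$ on the part of the boundary inside $B_r(Y)$. Hence $u\ge r^2/(2n)$ at some boundary point on $\p B_r(Y)$.
\end{proof}

\begin{lemm}\label{lemm:first}
Let $H_0=1+T+\osc f_0$. Then
\begin{equation}\label{first}
p\le\frac{CH_0}t\,w+\frac ut\quad\text{in }\Omega,\qquad |\na p|\le \frac{CH_0}t,\qquad 0\le\p_tF\le\frac{CH_0}t .
\end{equation}
Moreover, $u\le CH_0w$ in $\{z\ge\min f_0-1\}$.
\end{lemm}
\begin{proof}
Let $z_0=\min f_0-1$. On each plane $\{z=\text{const}\le z_0\}$ the mean of $w$ is $t$, so $w\ge ct$ there by Harnack's inequality. Since $p\le H_0$ on $\{z=z_0\}$, the maximum principle gives $p\le CH_0w/t$ in $\{z\ge z_0\}$. As $u\le tp$, the last claim follows. For $z\le z_0$ we have $p\le p(\cdot,0)+H_0\le u/t+CH_0w/t$.

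The gradient bound follows from interior estimates, applied to $p$ with \eqref{Lip} near $\p\Omega$ and to $p+z$ elsewhere. Finally, $u$ is smooth up to $\p\Omega$ and behaves there like $\frac12\dist(\cdot,\p\Omega)^2$. So \eqref{HS} gives
\begin{equation}\label{ratio}
\p_tF(x,t)=\lim p/w\quad\text{along the inner normal at }(x,F(x,t)),
\end{equation}
and the bound on $\p_tF$ follows.
\end{proof}

\subsection{A family of barriers}
For $h>0$ and $X\in\Omega$ define
\[
W_h(X)=\inf_{0<\sigma\le h}\ \inf_{|Y|\le\delta(\sigma)}\frac{u(X-\sigma e+Y)-u(X)}\sigma .
\]

\begin{lemm}\label{lemm:W}
The function $W_h$ is continuous and superharmonic in $\Omega$, it is nonincreasing in $h$, and $0\le W_h\le w$. If $|D^2u|\le M$ in $B_{2h}(X)$, then
\begin{equation}\label{expansion}
\big|W_h-w+\eps(h)|\na u|\big|\le CMh\quad\text{at }X.
\end{equation}
\end{lemm}
\begin{proof}
If $|Y|\le\delta(\sigma)$, then $\Omega_s-\sigma e+Y\subset\Omega_s$ for all $s\ge0$. So each difference quotient is nonnegative by \eqref{monotone}, and superharmonic in $\Omega$ by \eqref{obstacle}. The quotients are equicontinuous because $u\in C^1$. Hence their infimum is continuous and superharmonic. Taking $Y=0$ and $\sigma\to0$ gives $W_h\le w$. Under the last assumption each quotient equals $w+\sigma^{-1}Y\cdot\na u+O(M\sigma)$, and \eqref{expansion} follows because $\eps$ is nondecreasing.
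\end{proof}

We denote the source of the barrier $w+W_h$ by
\[
\ld_h=-\Delta(w+W_h)\ge\mu_0\quad\text{in }\Omega .
\]
From the definition of $\eps$ we also record that
\begin{equation}\label{cone}
|x-y|\le\eps(h)\sigma,\quad\sigma\ge h\quad\Longrightarrow\quad|x-y|+|f_0(x)-f_0(y)|\le\sigma .
\end{equation}

\section{Lower bounds for the source of the barrier}\label{section:geometry}

In this section $h$ is fixed, $\eps=\eps(h)$ and $\ld=\ld_h$. We freely use the scaling $u\mapsto r^{-2}u(r\,\cdot)$, which divides $h$ by $r$, divides $\ld$ by $r^d$, and leaves $\eps$ unchanged.

For $Y\in\Omega$, let $B(Y)$ be the ball of radius $\vp(Y)/(4C_0)$ about $Y$. On its double, $\vp$ lies between $\vp(Y)/2$ and $3\vp(Y)/2$. Let $D_r(Y)$ be the component of $\Omega\cap B_r(Y)$ that contains $Y$.

We often use \emph{Harnack chains}. A lower bound on a ball for a nonnegative superharmonic function propagates, up to a constant factor, along a bounded number of overlapping balls of comparable radii whose doubles lie in its domain. By \eqref{Lip}, this applies along any path of length at most $Cr$ on which $\vp\ge cr$.

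\subsection{Points that are not flat}

\begin{defi}
A point $Y\in\Omega$ is $N$-flat if there is a unit vector $\nu$ such that, with
\[
\ell(Z)=\vp(Y)+(Z-Y)\cdot\nu,\qquad \cH=B_{N\vp(Y)}(Y)\cap\{\ell>\vp(Y)/N\},
\]
we have $\cH\subset\Omega\setminus K$ and $|\na\vp-\nu|\le N^{-2}$ in $\cH$.
\end{defi}

\begin{lemm}\label{lemm:nonflat}
For each $N\ge2$ there is $c_N>0$ with the following property. Suppose that $Y\in\Omega$ is not $N$-flat and that $h\le c_N\eps\vp(Y)$. Then there is a path from $Y$, of length at most $\vp(Y)/c_N$, along which $\vp\ge c_N\vp(Y)$, and whose endpoint $Y'$ satisfies
\[
Y'\in K\qquad\text{or}\qquad\ld(B(Y'))\ge c_N\,\eps\,\vp(Y)^d .
\]
\end{lemm}
\begin{proof}
Suppose that the statement fails with $c_N=1/j$ for every $j$. Normalize the counterexamples so that $Y=0$ and $\vp_j(0)=1$. By \eqref{obstacle} and \eqref{Lip}, a subsequence of $u_j$ converges in $C^1_{\rm loc}(\Rr^n)$ to some $u\ge0$. Let $O$ be the component of $\{u>0\}$ containing $0$.

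Each compact subset of $O$ is disjoint from $K_j$ for large $j$, and its $\ld_j$-measure is $o(\eps_j)$. Hence $\Delta u=1$ in $O$, and the convergence is smooth there. By \eqref{expansion} and the harmonicity of $w_j$,
\[
\eps_j^{-1}\ld_j=\Delta\big(|\na u_j|+O(h_j/\eps_j)\big)\longrightarrow\Delta|\na u|
\]
in the sense of distributions in $O$. So $|\na u|$ is harmonic in $O$. It is not identically zero, hence it is positive.

Let $\nu=\na u(0)/|\na u(0)|$. The nonnegative harmonic function $|\na u|-\nu\cdot\na u$ vanishes at $0$, so it vanishes in $O$. Therefore $D^2u=\nu\otimes\nu$, and in $O$ we have $u=\ell^2/2+\text{const}$ with $\ell$ affine and positive and $\na\ell=\nu$. On $\p O$ we have $u=0$ and $\na u=0$. It follows that the constant is zero and that $O=\{\ell>0\}$. Thus $\vp=\ell$ in $O$, and $0$ is $N$-flat for large $j$, a contradiction.
\end{proof}

\subsection{Flat points}\label{subsection:flat}
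In this subsection $X_*$ is $N$-flat and $\vp(X_*)=1$. Balls $B_r$ and components $D_r$ are centered at $X_*$. We use a dimensional constant $R\ge10$, which is fixed in Section \ref{section:decay}. The number $N$ is large compared with $R$ and with all the other constants, and these do not depend on $N$. By flatness and \eqref{Lip},
\begin{equation}\label{flat}
|\vp-\ell|\le1/N\quad\text{in }\cH,\qquad\vp\le C/N\quad\text{in }B_{N/2}\cap\{|\ell|\le2/N\}.
\end{equation}
We choose dimensional constants $\theta_0$, $A$ and $\theta<\theta_0$, in this order and independently of $R$, so that
\begin{equation}\label{constants}
C_0\theta_0+\theta_0^2\le\frac1{2n},\qquad \frac{A\theta_0}2\ge2(2+C_0)^2,\qquad (A+1)C_0\theta+\theta^2\le\frac1{24n}.
\end{equation}
Define the bad set
\[
\cB=K\cup\{\ell<0,\ \vp\ge\theta\}.
\]
It consists of the initial domain and of the fluid that lies well behind the flat boundary. By \eqref{flat} and \eqref{Lip},
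\begin{equation}\label{sides}
Z\in B_{20R},\quad\vp(Z)\ge\theta\quad\Longrightarrow\quad\ell(Z)\ge\theta/2\quad\text{or}\quad\ell(Z)\le-\theta/(2C_0).
\end{equation}
For $0\le\sigma<1$, let $E_\sigma(r)$ be the component of $B_r\cap\{\vp>\sigma\}$ containing $X_*$. The width of the widest passage to $\cB$ is measured by
\[
s=\inf\{\sigma\ge0:E_\sigma(2R)\cap\cB=\emptyset\},\qquad \bar s=\inf\{\sigma\ge0:E_\sigma(10R)\cap\cB=\emptyset\}.
\]
Both infima are attained. A path from $X_*$ to $\cB$ has to leave $\cH$, so $s\le\bar s\le C/N$. Since $\p_z\vp\le0$, a point of $E_\sigma(r)$ that is moved downward inside $B_r$ stays in $E_\sigma(r)$.

\begin{lemm}\label{lemm:Hopf}
There are dimensional constants $C_1\ge4$ and $c_1\le1/2$, independent of $R$, such that the following holds.

(i) Suppose that $\bar s>0$, and let $E=E_{C_1\bar s}(10R)$. If $g\ge0$ is superharmonic in $D_{20R}$ and $g\ge1$ on $B(X_*)$, then $g\ge c\vp(Y)$ on $B(Y)$ for every $Y\in\overline E\cap B_{9R}$.

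(ii) If $s=0$, then $D_R\cap K=\emptyset$ and $\nu\cdot\na\vp\ge c_1$ in $D_R$.
\end{lemm}
\begin{proof}
We adapt Caffarelli's directional monotonicity argument \cite{C98}. Let $(\sigma,r)$ be $(\bar s,10R)$ or $(s,2R)$, so that $\Delta u=1$ in $E_\sigma(r)$. Let $g$ be superharmonic in $E_\sigma(r)$ and satisfy there
\begin{equation}\label{ghyp}
g\ge-C_0\vp,\qquad g\ge0\ \text{ where }\vp\ge\theta,\qquad g\ge\theta_0/2\ \text{ where }\vp\ge\theta_0 .
\end{equation}
Fix $Y\in E_\sigma(r)\cap B_{r-1}$ with $\vp(Y)\le2$, and a unit vector $\xi$. The function
\[
Ag-\xi\cdot\na u+(A+1)C_0\sigma-u+\frac{\sigma^2}2+\frac{|Z-Y|^2}{2n}
\]
of $Z$ is superharmonic in $E_\sigma(r)\cap B_1(Y)$. It is nonnegative on the part of the boundary where $\vp=\sigma$. On $\p B_1(Y)$ it is nonnegative by \eqref{constants}, in each of the ranges $\vp\le\theta$, $\theta\le\vp\le\theta_0$ and $\theta_0\le\vp\le2+C_0$. Evaluating at $Y$ gives
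\begin{equation}\label{trick}
Ag(Y)\ge|\na u(Y)|-(A+1)C_0\sigma .
\end{equation}

Now let $Y\in\Omega\cap\overline{E_\sigma(r)}\cap B_{r-2}$ satisfy $C_1\sigma\le\vp(Y)\le1$. In the double of $B(Y)$ we have $\Delta u=1$, so $|D^2u|\le C$ in $B(Y)$. By the divergence theorem, $B(Y)$ then contains a ball of radius $c\vp(Y)$ on which $|\na u|\ge c\vp(Y)$. If $C_1$ is large, \eqref{trick} gives $g\ge c\vp(Y)$ on that ball. If $g\ge0$ in the double of $B(Y)$, a Harnack chain extends the bound to $B(Y)$.

In case (i), \eqref{sides} and a Harnack chain in $\cH$ show that $g\ge c$ on $B(Y)$ for all $Y\in\overline{E_{\bar s}(10R)}$ with $\vp(Y)\ge\theta_0$. So a constant multiple of $g$ satisfies \eqref{ghyp}, and (i) follows.

In case (ii) we take $g=\nu\cdot\na u$. It satisfies \eqref{ghyp}, because $g\ge\vp/2$ in $\cH$. By \eqref{trick} it is nonnegative in $E_0(2R)\cap B_{2R-1}$. The previous step gives $g\ge c_1\vp$ in $D_R\cap\{\vp\le1\}$, and the rest of $D_R$ lies in $\cH$.
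\end{proof}

\begin{lemm}\label{lemm:steep}
If $\bar s>0$, then $Z-\sigma e\in\cB$ for all $Z\in\cB\cap B_{4R}$ and $0\le\sigma\le5R$.
\end{lemm}
\begin{proof}
Let $\eta=\theta/(100C_0R)$. Since $\p_z\vp\le0$, we have $\nu\cdot e\le N^{-2}\le\eta$.

Suppose that $\nu\cdot e<-\eta$. Then every $Z\in B_{10R}$ has a point of $\cH$ vertically below it, so $Z\notin K$. If $\ell(Z)<0$, that point can be chosen with $\ell=2/N$, so $\vp(Z)\le3/N<\theta$. Thus $\cB\cap B_{10R}=\emptyset$, which contradicts $\bar s>0$.

Hence $|\nu\cdot e|\le\eta$. The claim now follows from \eqref{sides}, since $K$ and $\{\vp\ge\theta\}$ are invariant under downward translations.
\end{proof}

\begin{lemm}\label{lemm:width}
If $s>0$, then $\bar s\ge c\,w(X_*)$.
\end{lemm}
\begin{proof}
Let $E$ be as in Lemma \ref{lemm:Hopf}(i). By that lemma and Harnack's inequality, $-\p_z\vp=w/\vp\ge c\,w(X_*)$ in $E\cap B_{9R}$. Hence
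\begin{equation}\label{down}
\vp(Y-e)\ge c\,w(X_*)\qquad\text{for }Y\in E\cap B_{3R}.
\end{equation}
Let $E'$ be the set of points that lie in $K$, or can be joined to $\cB$ by a path in $B_{4R}\cap\{\vp>\bar s\}$. Let $r=8nC_1\bar s$.

We claim that each $Z\in\Omega\cap B_{2R}$ is within distance $r$ of $E\cup E'$. By Lemma \ref{lemm:nondeg}, $B_r(Z)$ contains a point of $K$ or a point $Z'$ with $\vp(Z')\ge4C_1\bar s$. In the second case, the same lemma with radius $1$ joins $Z'$, within $\{\vp>2C_1\bar s\}$, to $K$ or to a point with $\vp\ge\theta$. By \eqref{sides}, such a point lies in $\cB$ or in $E$. This proves the claim.

Since $s>0$, there is a path in $\Omega\cap B_{2R}$ from $X_*\in E$ to a point of $\cB$, and this point belongs to $E'$. By connectedness, there are $Y_1\in E\cap B_{3R}$ and $Y_2\in E'$ with $|Y_1-Y_2|\le3r$. If $w(X_*)/\bar s$ is larger than a suitable constant, \eqref{down} gives $\vp>\bar s$ on the segment from $Y_1-e$ to $Y_2-e$. So $Y_2-e\in E_{\bar s}(10R)$. By Lemma \ref{lemm:steep}, $Y_2-e$ lies in $K$ or is joined to $\cB$ within $B_{10R}\cap\{\vp>\bar s\}$. This contradicts the definition of $\bar s$.
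\end{proof}

\begin{lemm}\label{lemm:tube}
Let $M\ge1$, and let $N$ be large depending on $M$. Assume that $\eps/M\le\bar s\le Ms$ and $h\le c(M)\eps^2$. If $g\ge0$ is superharmonic in $D_{20R}$ and $g\ge1$ on $B(X_*)$, then
\[
\int_{D_{20R}}g\,d\ld\ge c(M)\,\eps^d\,\bar s .
\]
\end{lemm}
\begin{proof}
In this proof constants may depend on $M$. Let $s_-=\bar s/(2M)<s$, and let $E$ be as in Lemma \ref{lemm:Hopf}(i). Take a path from $X_*=(x_*,z_*)$ to $\cB$ in $B_{2R}\cap\{\vp>s_-\}$. For $\sigma\in[0,1]$, let $\gamma_\sigma$ be its vertical projection onto the plane $\{z=z_*-2R-\sigma\}$. Then $\gamma_\sigma$ lies in $B_{4R}\cap\{\vp>s_-\}$ and starts in $E$. By Lemma \ref{lemm:steep}, it ends in $\cB$.

\emph{Step 1: each $\gamma_\sigma$ contains a point that is not flat and is close to $E$.} Let $\cA\supset E$ be the open set of points that can be joined to $E$ by a segment of length less than $2C_1\bar s$ on which $\vp>s_-/2$. If $Y\in\overline\cA\cap B_{4R}$ and $Y\notin E$, then $\vp(Y)\le C_1(1+2C_0)\bar s$; otherwise $\vp>C_1\bar s$ on the whole segment and $Y\in E$. We claim that for some $N'=N'(M)$ there is
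\[
Y_\sigma\in\gamma_\sigma\cap\overline\cA\quad\text{which is not $N'$-flat and satisfies}\quad s_-\le\vp(Y_\sigma)\le C\bar s .
\]

If $\gamma_\sigma\subset\cA$, its endpoint is in $\cB$, hence not in $E$. So $\vp\le C\bar s<\theta$ at the endpoint, which therefore lies in $K$ and is not flat.

Otherwise, let $Y$ be the first point of $\gamma_\sigma$ outside $\cA$. It is joined to some $Y_1\in\overline E$ by a segment of length at most $2C_1\bar s$ on which $\vp\ge s_-/2$. Suppose that $Y$ is $N'$-flat, with direction $\nu'$ and flat region $\cH'$. For large $N'$, \eqref{flat} shows that the segment lies in $\cH'$. Translate it by $\frac32C_1\bar s\,\nu'$. Since $\vp$ increases in the direction $\nu'$, the translate of $Y_1$ is in $E$. By \eqref{flat}, $\vp>C_1\bar s$ on the translated segment. So $Y+\frac32C_1\bar s\,\nu'\in E$, and then $Y\in\cA$. This contradiction proves the claim.

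We apply Lemma \ref{lemm:nonflat} at $Y_\sigma$, which is allowed because $h\le c\eps^2$ and $\vp(Y_\sigma)\ge c\eps$. We obtain a path $\Gamma_\sigma$ from $\overline E$, through $Y_\sigma$, to a point $Y'_\sigma$. Its length is at most $C\bar s$, which is less than $1/10$ for large $N$, and $c\bar s\le\vp\le C\bar s$ along it. Moreover, either $Y'_\sigma\in K$ or $\ld(B(Y'_\sigma))\ge c\eps\bar s^d$.

\emph{Step 2: the case where $Y'_\sigma\notin K$ for all $\sigma$.} By Lemma \ref{lemm:Hopf}(i) and a Harnack chain, $g\ge c\bar s$ on $B(Y'_\sigma)$. Balls that come from levels more than $C\bar s$ apart are disjoint, so we can select at least $c/\bar s$ disjoint ones. Since $\bar s\ge\eps/M$,
\[
\int g\,d\ld\ge c\eps\bar s^d\ge c\eps^d\bar s .
\]

\emph{Step 3: the case where $Y'_\sigma\in K$ for some $\sigma$.} Let $z_0$ be the lowest height on $\Gamma_\sigma$. At the projection of $Y'_\sigma$ to $\Rr^d$ we have $f_0>z_0$. The vertical segment of length $3$ below the initial point of $\Gamma_\sigma$ lies in $\overline E$, which does not meet $K$. So $f_0\le z_0-2$ at the projection of the initial point. Hence $f_0(x_1)=z_0-1$ at some point $x_1$ of the projection of $\Gamma_\sigma$.

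Let $|y-x_1|\le c'\eps$ with $c'$ small. By \eqref{cone}, $|f_0(y)-f_0(x_1)|\le1/2$. Project $\Gamma_\sigma$ vertically onto the plane $\{z=f_0(y)\}$. The projected path starts in $\overline E$, has length at most $C\bar s$, lies in $\{\vp\ge c\bar s\}$, and passes through $(x_1,f_0(y))$. By Lemma \ref{lemm:Hopf}(i) and a Harnack chain, $g\ge c\bar s$ on a ball of radius $c\bar s$ about this point. If $c'$ is small, that ball contains $(y,f_0(y))$. Therefore
\[
\int g\,d\ld\ge\int g\,d\mu_0\ge c\bar s\,(c'\eps)^d .\qedhere
\]
\end{proof}

\subsection{Choice of the scale}
For $X\in\Omega$ we define the \emph{regularity radius}
\[
\rho(X)=\sup\big\{r\ge0:\ D_r(X)\cap K=\emptyset\text{ and }\nu\cdot\na\vp\ge c_1\text{ in }D_r(X)\text{ for some unit vector }\nu\big\}.
\]
The defining property passes to connected subsets, and $K$ lies vertically below $X$. Hence
\begin{equation}\label{rho}
\rho(X)\le(z-f_0(x))_+,\qquad \rho(Y)\le\rho(X)+2r\quad\text{for }Y\in D_r(X).
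\end{equation}

\begin{prop}\label{prop:source}
Let $X_0\in\Omega\setminus K$ satisfy $\vp(X_0)=1$ and $\rho(X_0)<R$, and let $h\le c\eps^2$. There is $R_*\ge1$ such that every superharmonic $g\ge0$ in $D_{R_*}(X_0)$ with $g\ge1$ on $B(X_0)$ satisfies
\[
\int_{D_{R_*}(X_0)}g\,d\ld\ge c\,\eps^dR_*^2\,\big(w(X_0)+\eps\big).
\]
\end{prop}
\begin{proof}
Let $r_j=\vp(X_j)$. As long as $X_j$ is $N$-flat, with direction $\nu_j$, we set $X_{j+1}=X_j+10r_j\nu_j$. Then $X_{j+1}\notin K$ and $10\le r_{j+1}/r_j\le12$. Since $\vp$ is bounded on $\Omega\setminus K$, we reach a first point $X_J$ that is not $N$-flat. For $j<J$, let $\ell_j$, $\cB_j$, $s_j$ and $\bar s_j$ be the objects of Section \ref{subsection:flat} at $X_j$, with $s_j$ and $\bar s_j$ measured in units of $r_j$. Set $s_J=1$.

We first show that
\begin{equation}\label{next}
\bar s_j\le12s_{j+1}\qquad\text{for }j<J.
\end{equation}
This is clear if $j+1=J$. Otherwise, scale so that $r_j=1$, and let $0\le\sigma<\bar s_j$. Take a path in $B_{10R}(X_j)\cap\{\vp>\sigma\}$ from $X_j$ to $\cB_j$. If it does not end in $K$, extend it by Lemma \ref{lemm:nondeg} with radius $R$. On the extension $\vp>\theta/2$, so by \eqref{flat} it stays in $\{\ell_j<0\}$. It ends in $K$, or at a point where $\vp\ge R/(2n)\ge\theta r_{j+1}$.

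In the latter case $\ell_j\le-\theta/(2C_0)$ at the endpoint, by \eqref{sides}. Comparing both affine functions with $\vp$ at $X_{j+1}$ gives $|\ell_j-\ell_{j+1}|\le C/N$ in $B_{11R}(X_j)$. So in both cases the endpoint lies in $\cB_{j+1}$. After adding the segment from $X_{j+1}$ to $X_j$, we have a path in $B_{2Rr_{j+1}}(X_{j+1})\cap\{\vp>\sigma\}$ from $X_{j+1}$ to $\cB_{j+1}$. This proves \eqref{next}.

By Harnack chains, $g\ge C_2^{-j}$ on $B(X_j)$ whenever $R_*\ge C12^j$, where $C_2$ is dimensional. Let $M=144C_2$, and choose $j\in\{0,\dots,J\}$ that maximizes $M^{-j}s_j$. With $w_0=w(X_0)+\eps$, we claim that
\begin{equation}\label{surplus}
s_j\ge cM^jw_0 .
\end{equation}
If $J=0$, this follows from \eqref{Lip}. If $J\ge1$, then $s_0>0$ by Lemma \ref{lemm:Hopf}(ii), because $\rho(X_0)<R$. Lemma \ref{lemm:width} and \eqref{next} give $s_1\ge c\,w(X_0)$. Also $w(X_0)\ge\eps/4$, by \eqref{expansion} and $W_h\ge0$. Since $s_j\ge M^{j-1}s_1$, we obtain \eqref{surplus}.

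If $j<J$, then $c\eps\le\bar s_j\le12s_{j+1}\le12Ms_j$, with constants independent of $N$. So we can fix $N$ such that Lemma \ref{lemm:tube} applies at $X_j$. It gives
\begin{equation}\label{stage}
\int g\,d\ld\ge c\,C_2^{-j}r_j^d\,\eps^ds_j .
\end{equation}
If $j=J$, we use Lemma \ref{lemm:nonflat} at $X_J$. If the path given by that lemma reaches $K$, it crosses $\p K$ at some point $Y''$, and $\mu_0(B(Y''))\ge c(\eps r_J)^d$ by \eqref{cone}. In either alternative, a Harnack chain gives \eqref{stage} again.

Only points of $D_{C12^j}(X_0)$ were used. By \eqref{surplus} and \eqref{stage}, $\int g\,d\ld\ge c\,144^j\eps^dw_0$. This is the claim, with $R_*=C12^j$.
\end{proof}

\section{Decay of the pressure near waiting points}\label{section:decay}

We set
\[
U=\vp\,(\vp+\rho)\quad\text{in }\Omega .
\]
In $K$ we have $U=2u$, which is harmonic.

\begin{prop}\label{prop:gain}
There are dimensional constants $c_*,c>0$ such that the following holds. Let $X\in\Omega\setminus K$ and $r=\vp(X)+\rho(X)$. Suppose that $h\le c_*\eps^2r$, where $\eps=\eps(h)$. Let $b\ge0$, and let $q\in C(\Omega)$ satisfy $-\Delta q\ge\ld_h$ and $q\ge-bU$ in $\Omega$. Then
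\[
\max\{q(X),\,bU(X)\}\ge c\,\eps^d\big(w(X)+\eps\vp(X)\big).
\]
\end{prop}
\begin{proof}
Scale so that $r=1$. We first choose a point $X_0\in D_1(X)\setminus K$ with $c\le\vp(X_0)\le C$ and $\rho(X_0)\le2$, such that
\begin{equation}\label{BHP}
g_1(X)\ge c\,\vp(X)\inf_{B(X_0)}g_1,\qquad g_2(X)\le C\vp(X)\,g_2(X_0).
\end{equation}
Here $g_1$ is any nonnegative superharmonic function in $D_1(X)$. The function $g_2$ is either $w$, or any nonnegative harmonic function in $D_1(X)$ that vanishes on $\p\Omega$.

Let $c_2$ be a small dimensional constant. If $\vp(X)\ge c_2$, we take $X_0=X$. Otherwise $\rho(X)>1/2$, so $D_{1/2}(X)$ does not meet $K$, and $\nu\cdot\na\vp\ge c_1$ in it for some $\nu$. By \eqref{Lip}, $\vp$ increases there along a cone of directions about $\nu$, of dimensional opening. Hence, in a cylinder of dimensional size about $X$, the set $D_{1/2}(X)$ is the epigraph of a function with dimensional Lipschitz constant, and the graph lies in $\p\Omega$.

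In this case we take $X_0=X+c_3\nu$ with $c_3$ small and dimensional. The function $\nu\cdot\na u$ is harmonic in $D_{1/2}(X)$ and lies between $c_1\vp$ and $C_0\vp$. The boundary Harnack principle in Lipschitz domains \cite{CS} then gives \eqref{BHP}. For the first inequality, we apply it to the capacitary potential of $B(X_0)$, which bounds $g_1/\inf_{B(X_0)}g_1$ from below.

We now fix $R\ge10$ so large that $\rho(X_0)<R\vp(X_0)$ in both cases. This is consistent, because $c_1$ does not depend on $R$.

Let $R_*$ be given by Proposition \ref{prop:source} at $X_0$, and let $D=D_{CR_*}(X)$ with $C$ large. Let $G_D$ be the Green function of $D$. For $Y\in B(X_0)$ we have $G_D(Y,\cdot)\ge c$ on $B(X_0)$. So Proposition \ref{prop:source} bounds the Green potential $G_D\ld_h$ from below on $B(X_0)$. By \eqref{BHP},
\[
G_D\ld_h(X)\ge c\,\eps^dR_*^2\,\vp(X)\big(w(X_0)+\eps\big)\ge c\,\eps^dR_*^2\big(w(X)+\eps\vp(X)\big).
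\]
By \eqref{Lip} and \eqref{rho}, $U\le C'R_*\vp$ in $D$. Let $\Phi$ be the harmonic function in $D$ with boundary values $C'R_*\vp$. Then $\Phi\le CR_*^2$, so \eqref{BHP} gives $\Phi(X)\le CR_*^2\vp(X)=CR_*^2U(X)$. The superharmonic function $q+b\Phi$ is nonnegative in $D$, so it dominates $G_D\ld_h$. Thus
\[
q(X)\ge R_*^2\Big(c\,\eps^d\big(w(X)+\eps\vp(X)\big)-CbU(X)\Big).
\]
Since $R_*\ge1$, the claim follows.
\end{proof}

We now iterate this gain over the scales $h_i=8^{-i}h_0$. Set
\[
\eps_i=\eps(h_i),\qquad \Pi_k=\prod_{i=1}^k(1+c_4\eps_i^d)^{-1},\qquad m(y)=\inf_{k\ge0}\big(\Pi_k+2^ky\big),
\]
where $c_4\le1$ is a small dimensional constant.

\begin{prop}\label{prop:decay}
Assume \eqref{growth}, and let $h_0\le1$ be small depending on $d$ and $\om$. Then for all $k\ge0$,
\begin{equation}\label{decay}
p\le\frac{CH_0}t\,\Pi_k\,w+\frac{2^k}t\,U\quad\text{in }\Omega .
\end{equation}
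Consequently, with $\zeta(X)=\dist(X,\p\Omega)+(z-f_0(x))_+$ and a constant $C'$ depending on $d$, $\om$ and $H_0$,
\begin{equation}\label{speed}
|\na p|\le\frac{C'}t\,m(\zeta)\quad\text{in }\Omega,\qquad 0\le\p_tF\le\frac{C'}t\,m\big((F-f_0)^{1/2}\big).
\end{equation}
\end{prop}
\begin{proof}
Define
\[
b_k=\frac{2^k}t,\qquad S_k=\sum_{i\ge k}2^{k-1-i}(w+W_{h_i}).
\]
By Lemma \ref{lemm:W}, $S_k$ is superharmonic and $w\le S_k\le S_{k+1}\le2w$. Let $a_k$ be the least $a\ge0$ such that $p\le aS_k+b_kU$ in $\Omega$. Then $a_0\le CH_0/t$ by \eqref{first}, and $a_{k+1}\le a_k$. We claim that
\begin{equation}\label{step}
a_{k+1}\le\max\Big\{\frac{2^{-k}}t,\ \frac{a_k}{1+c_4\eps_{k+1}^d}\Big\}.
\end{equation}
Since $\Pi_k\ge2^{-k}$, this gives $a_k\le CH_0\Pi_k/t$ by induction, and hence \eqref{decay}.

To prove \eqref{step}, write $a=a_{k+1}$ and $S=S_{k+1}$, and assume that $ta\ge2^{-k}$. For $a'\ge0$, the function $a'S+b_{k+1}U-p$ is superharmonic in $K$. It is bounded below there, because $u\ge t\,p(\cdot,0)$. So it is nonnegative in $K$ if it is nonnegative on $\p K$. Hence, for every $a'\in[0,a)$, there is a point of $\Omega\setminus K$ where $p>a'S+b_{k+1}U$.

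The solution is smooth, so $\na\vp$ is continuous up to $\p\Omega$, where it equals the inner normal. Therefore $\vp+\rho$ has a positive lower bound on $\Omega\setminus K$, and by \eqref{Lip} so does $U/S$. Taking $a'$ close to $a$, we find $X\in\Omega\setminus K$ with
\[
p(X)>aS(X)+\tfrac32b_kU(X).
\]
Comparing this with $p\le a_kS+b_kU$ gives
\begin{equation}\label{upper}
b_kU(X)\le4(a_k-a)\,w(X).
\end{equation}

Let $r=\vp(X)+\rho(X)$, and let $i\ge k+1$ be the first index with $h_i\le c_*\eps_i^2r$. It exists by \eqref{growth}. The function $q=2^{i-k}(S-p/a)$ satisfies
\[
-\Delta q\ge\ld_{h_i},\qquad q\ge-\frac{2^{i+1}}{ta}\,U,\qquad q(X)<0 .
\]
So Proposition \ref{prop:gain} yields
\begin{equation}\label{lower}
\frac{2^i}{ta}\,U(X)\ge c\,\eps_i^d\big(w(X)+\eps_i\vp(X)\big).
\end{equation}
In particular $r\ge c\,4^{-i}\eps_i^{d+1}$, because $U(X)=r\vp(X)$ and $ta\ge2^{-i}$.

Suppose that $i>k+1$. By the minimality of $i$, we have $r<8h_i/(c_*\eps_i^2)$. Then \eqref{growth} gives
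\[
h_i\ge c\,4^{-i}\eps_i^{d+3}\ge c(\om)\,4^{-i}h_i^{1/3},
\]
that is, $h_0^{2/3}\ge c(\om)$. This is false for small $h_0$. So $i=k+1$, and \eqref{upper} and \eqref{lower} give $a_k-a\ge c_4\eps_{k+1}^da$. This proves \eqref{step}.

The first bound in \eqref{speed} follows from \eqref{decay}, \eqref{Lip}, \eqref{rho} and the estimate $|\na p|\le Cp/\dist(\cdot,\p\Omega)$.

For the second bound, let $X\in\Omega\setminus K$ and $r=\vp(X)+\rho(X)\le CH_0$. By \eqref{growth}, $h=c'r^2$ satisfies $h\le c_*\eps(h)^2r$ if $c'=c'(\om,H_0)$ is small. Proposition \ref{prop:gain} with $q=w+W_h$ and $b=0$ gives $w(X)\ge c\,\eps(h)^{d+1}\vp(X)$. Using \eqref{growth} again, we get $U(X)\le C'r^{1/2}w(X)$. We insert this in \eqref{decay}, let $X$ tend to $\p\Omega$, and use \eqref{ratio} and \eqref{rho}.
\end{proof}

\section{Proof of Theorems \ref{theo:main}(i) and \ref{theo:modulus}(i)}\label{section:proof}

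Let $f_0$ be any function with modulus $\om$. Its mollifications $f_0^j$ have the same modulus. Smooth solutions are viscosity solutions, so the comparison principle \cite{STT} gives $F^j\to F$ uniformly.

By \eqref{first} and \eqref{monotone}, the pressures $p^j$ are uniformly Lipschitz in $(X,t)$ for $t$ in compact subsets of $(0,\infty)$. Any limit is continuous, harmonic in $\Omega_t$ and zero outside, and $p+z$ is bounded in $\Omega_t$. So $p^j$ converges locally uniformly to the pressure $p$ of the solution. It follows that $u^j\to u$ in $C^1_{\rm loc}$, and that \eqref{monotone}, \eqref{obstacle} and \eqref{Lip} hold for the limit. None of this uses an assumption on $\om$.

\begin{proof}[Proof of Theorem \ref{theo:modulus}(i)]
By \eqref{Osgood2} we have $\sum\eps_i^d=\infty$. So $\Pi_k\to0$, and $m(y)\to0$ as $y\to0$. Fix $(x_0,t_0)$ with $0<t_0<T$.

Suppose first that $F(x_0,t_0)>f_0(x_0)$. There is $r\in(0,1/2)$ such that, for large $j$ and $t$ near $t_0$, the ball of radius $2r$ about $Z=(x_0,F^j(x_0,t))$ does not meet $K^j$. We drop the index $j$. For $Y\in\Omega\cap B_r(Z)$ and a unit vector $\xi$, the function
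\[
\Lambda w-\xi\cdot\na u-u+\frac{|X-Y|^2}{2n}
\]
of $X$ is harmonic in $\Omega\cap B_r(Y)$ and nonnegative on $\p\Omega$. By Lemma \ref{lemm:first} and \eqref{Lip}, on $\Omega\cap\p B_r(Y)$ it is at least
\[
\Big(\frac\Lambda{CH_0}-1\Big)\frac{\vp^2}2-C_0\vp+\frac{r^2}{2n}.
\]
This is nonnegative if $\Lambda=\Lambda(r,H_0)$ is large. Hence $|\na u|\le\Lambda w$ in $\Omega\cap B_r(Z)$.

By Lemma \ref{lemm:reg}, all spatial derivatives of $F^j$, and of $p^j$ up to the free boundary, are bounded uniformly in $j$ near this point. Both functions are uniformly Lipschitz in $t$. By interpolation, $\na F^j$ and $\na p^j$ are equicontinuous in space and time there. So we can pass to the limit in \eqref{HS}. Thus $F$ is $C^1$ near $(x_0,t_0)$ and smooth in $x$, the gradient $\na p$ is continuous up to the free boundary, and \eqref{HS} holds.

Suppose now that $F(x_0,t_0)=f_0(x_0)$. By \eqref{speed}, the Lipschitz constant of $F$ in $t$ on a neighborhood of $(x_0,t_0)$ tends to zero as the neighborhood shrinks. So $\p_tF(x_0,t_0)=0$, and $\p_tF$ is continuous at this point. Likewise, $\na p(X,t)\to0$ as $(X,t)\to(x_0,f_0(x_0),t_0)$.

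Since $f=F-t$ and $v(x,z,t)=-\na p(x,z+t,t)-e$, the solution is classical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(i)]
We take $\om(s)=Ls$, with $L>0$ since the case $L=0$ is trivial. The solution is classical by Theorem \ref{theo:modulus}(i). It remains to prove H\"older bounds for smooth solutions, with constants depending only on $d$, $L$ and $\tau$. The slope does not increase, so we may restart the solution at later times. It is therefore enough to consider $\tau\le t\le1$ with $\tau\le1/2$.

Here $\Pi_k=2^{-k\gamma}$ with $c(1+L)^{-d}\le\gamma\le1$. Hence $m(y)\le Cy^\alpha$ for $y\le1$, where $\alpha=\gamma/2$. By \eqref{speed} and \eqref{first},
\begin{equation}\label{size}
|\na p|\le C\min\{1,\zeta\}^\alpha .
\end{equation}
We claim that also
\begin{equation}\label{Hessian}
|D^2p|\le C\min\{1,\zeta\}^{\alpha-1}.
\end{equation}
Note that $\zeta$ is Lipschitz. Let $\zeta'=\min\{1,\zeta(X)\}$. If $\dist(X,\p\Omega)\ge c\zeta'$, then \eqref{Hessian} follows from \eqref{size} and interior estimates. Otherwise, the boundary point $Z$ closest to $X$ is the center of a ball of radius comparable to $\zeta'$ that contains $X$ and does not meet $K$. In this ball $p\le C\zeta'^{1+\alpha}$. Moreover, $|\na u|\le(1+L)w$ by \eqref{monotone}. So Lemma \ref{lemm:reg} gives \eqref{Hessian}.

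Two points $X,Y\in\Omega$ can be joined in $\Omega$ by a path of length at most $C|X-Y|$. We use \eqref{Hessian} if $|X-Y|\le c\zeta'$, and \eqref{size} otherwise. This gives $\|\na p\|_{C^\alpha(\overline{\Omega_t})}\le C$.

For $t<t'$, \eqref{first} and \eqref{monotone} give $0\le p(\cdot,t')-p(\cdot,t)\le C(t'-t)$. Interpolating with the $C^{1,\alpha}$ bound in the Lipschitz domain $\Omega_t$, we obtain
\[
|\na p(\cdot,t')-\na p(\cdot,t)|\le C(t'-t)^{\alpha/(1+\alpha)}\quad\text{in }\overline{\Omega_t}.
\]
So $\na p$ is bounded in $C^{\alpha/2}$ on the closed space-time fluid region.

Finally, on the free boundary $\na p$ takes values in the convex cone $\{Y:|Y|\le-(1+L)\,Y\cdot e\}$. On this cone the map $Y\mapsto|Y|^2/(-Y\cdot e)$ is Lipschitz. Since $F$ is Lipschitz in $(x,t)$, \eqref{HS} shows that $\p_tF$ is bounded in $C^{\alpha/2}$. This proves the theorem, since $\alpha/2\ge c(1+L)^{-d}$.
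\end{proof}

\section{Proof of Theorems \ref{theo:main}(ii) and \ref{theo:modulus}(ii)}\label{section:sharp}

We use two results of Caffarelli \cite{C98} (see also \cite{PSU}) on nonnegative solutions of $\Delta u=\chi_{\{u>0\}}$. We write $z_-=\max\{-z,0\}$.
\begin{itemize}
\item[(a)] A solution in $\Rr^n$ with quadratic growth is convex.
\item[(b)] Suppose that $0$ is a free boundary point, and that $|u-z_-^2/2|$ is at most a small dimensional constant in $B_1$. Then in $B_c$ the free boundary is a graph over $x$ with a dimensional $C^{1,\alpha}$ bound.
\end{itemize}

\begin{prop}\label{prop:needle}
There are dimensional constants $\eps_*$ and $C$ such that the following holds. Let $f_0(x)=-\om(\dist(x,\Zz^d))$, and assume that $\eps(\sigma)\le\eps_*$ for small $\sigma$. Then there are $t_*>0$ and $C'>0$ such that $F(0,t)=0$ for $t\le t_*$, and for all small $r>0$,
\begin{equation}\label{needle}
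F\Big(0,\ t_*+C'r\exp\Big(C\int_r^1\eps(\sigma)^d\,\frac{d\sigma}\sigma\Big)\Big)\ge r .
\end{equation}
\end{prop}
\begin{proof}
Balls are now centered at the origin. If $r_0$ is small, every $Y=(x,z)\in\overline K\cap B_{r_0}$ satisfies $\om(|x|)\le-z$, and hence $|x|\le\delta(2|Y|)$. Thus
\begin{equation}\label{thin}
K\cap B_{r_0}\subset\{z<0,\ |x|\le2\eps_*|Y|\},\qquad\mu_0(B_r)\le C\big(r\,\eps(2r)\big)^d\quad\text{for }r\le r_0 .
\end{equation}

\emph{Step 1: $F(\cdot,t)$ is largest at $0$.} For $a\in(0,1/2)$, let $X^*$ be the reflection of $X$ in $\{x_1=a\}$. In the slab $\{a-\frac12<x_1<a\}$ we have $\chi_K(X^*)\le\chi_K(X)$. The function $u(X^*)-u(X)$ is bounded, and it vanishes on the boundary of the slab. By \eqref{obstacle} it is subharmonic where it is positive. So it is nonpositive. Hence $F(2a,x_2,\dots,x_d,t)\le F(0,x_2,\dots,x_d,t)$, and the same argument applies to the other variables.

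\emph{Step 2: the waiting time.} Choose $\bar u$ homogeneous of degree two, smooth and positive away from the origin, with $|\Delta\bar u|\le1$, and equal to $c(z^2-2|x|^2)$ in the cone $\{z\le-2|x|\}$. It is superharmonic in this cone. For small $\eps_*$, \eqref{thin} then gives $\Delta\bar u\le1-\chi_K$ in $B_{r_0}$. By comparison, if $u(\cdot,t)\le\bar u$ on $\p B_r$ for some $r\le r_0$, then $u(0,t)=0$, that is, $F(0,t)=0$.

Therefore $t_*=\sup\{t:F(0,t)=0\}$ is positive. It is finite because $F\ge\min f_0+t$. From now on $u$, $w$, $p$ and $\Omega$ are taken at time $t_*$. Since $u$ is continuous in $t$, the maximality of $t_*$ implies
\begin{equation}\label{threshold}
\max_{\p B_r}u\ge cr^2\qquad\text{for all }r\le r_0 .
\end{equation}
Also $u\le C|Y|^2$ by \eqref{Lip}, and $\Omega\subset\{z<0\}$ by Step 1.

\emph{Step 3: flatness at the time $t_*$.} Given $\eta>0$, if $\eps_*$ and $r/r_0$ are small, then
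\begin{equation}\label{close}
|u-z_-^2/2|\le\eta r^2\quad\text{in }B_r .
\end{equation}
Indeed, take a limit of rescalings with $\eps_*\to0$ and $r/r_0\to0$. By \eqref{thin}, it solves $\Delta u=\chi_{\{u>0\}}$ in $\Rr^n$, with quadratic growth. By (a) its zero set is convex. This set contains $\{z\ge0\}$, and by \eqref{threshold} it contains no neighborhood of the origin. So it equals $\{z\ge0\}$, and the limit is $z_-^2/2$.

We fix a small dimensional $\eta$. By \eqref{close} and \eqref{thin}, a point $Z\in\p\Omega$ with $|Z|=r>0$ small lies close to $\{z=0\}$, and $B_{r/2}(Z)\cap K=\emptyset$. So (b) applies at $Z$, at scale $r/2$. Boundary estimates for harmonic functions and a Harnack chain then give
\begin{equation}\label{gradZ}
|\na p(Z)|\le Cp(-re)/r,\qquad|\na F|\le C\quad\text{at }Z.
\end{equation}

\emph{Step 4: a lower bound for the pressure.} Let $g$ be continuous, vanish on $\{z\ge0\}$, and have a measure as its Laplacian. Green's formula in a half ball gives
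\[
\psi_g(r):=r^{-n-1}\int_{\p B_r}z_-\,g\,d\cH^{d},\qquad\psi_g'(r)=r^{-n-1}\int_{B_r}z_-\,d(\Delta g),
\]
where $\cH^d$ is surface measure. We first take $g=w$. Let
\[
I(r)=r^{-n-1}\int_{B_r}z_-\,d\mu_{t_*}.
\]
We have $0\le\psi_w\le C$ by \eqref{Lip}, and $\Delta w=\mu_{t_*}-\mu_0$. So \eqref{thin} gives, for a small fixed $r_1$ and all $r<r_1$,
\[
\int_r^{r_1}I(\sigma)\,d\sigma\le C+C\int_r^1\eps(\sigma)^d\,\frac{d\sigma}\sigma .
\]
Next we take $g=p$. The function $\psi_p$ is positive and nondecreasing, and $p(-re)\le Cr\psi_p(r)$ by Harnack's inequality. By \eqref{gradZ}, $\Delta p\le C\psi_p(r)\,\mu_{t_*}$ in $B_r\setminus\{0\}$. Hence $\psi_p'\le CI\psi_p$, and therefore
\begin{equation}\label{psi}
\psi_p(r)\ge c\,\psi_p(r_1)\exp\Big(-C\int_r^1\eps(\sigma)^d\,\frac{d\sigma}\sigma\Big).
\end{equation}

\emph{Step 5: conclusion.} Choose $Y\in\p B_r$ with $p(Y,t_*)\ge cr\psi_p(r)$. By \eqref{monotone} and \eqref{Lip}, for $\tau>0$,
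\[
c\tau r\psi_p(r)\le u(Y,t_*+\tau)\le C\big(r+F(0,t_*+\tau)\big)^2 .
\]
Thus $F(0,t_*+\tau)\ge r$ when $\tau\ge Cr/\psi_p(r)$. With \eqref{psi} this gives \eqref{needle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:modulus}(ii)]
The integral in \eqref{Osgood2} converges, so $\eps(\sigma)\to0$ as $\sigma\to0$. By Proposition \ref{prop:needle}, $F(0,t)=0$ for $t\le t_*$, while $F(0,t_*+\tau)\ge c'\tau$ for small $\tau>0$ and some $c'>0$. So $F(0,\cdot)$ is not differentiable at $t_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(ii)]
Here $\eps\equiv(1+L)^{-1}$. For large $L$, Proposition \ref{prop:needle} applies and $b=C(1+L)^{-d}\le1/2$. By \eqref{needle}, $F(0,t_*+C'r^{1-b})\ge r$ for small $r$. Hence $F(0,t_*+\tau)\ge c'\tau^{1+2b}$ for small $\tau$. Since $F(0,t_*)=\p_tF(0,t_*)=0$, the H\"older exponent of $\p_tF(0,\cdot)$ at $t_*$ is at most $2b$.
\end{proof}

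\appendix
\section{Regularity away from the initial surface}\label{appendix}

The two statements below are known, and we recall the arguments. The notation is that of Section \ref{section:reformulation}.

\begin{lemm}\label{lemm:reg}
Let $Z\in\p\Omega$. Assume that $B_r(Z)\cap K=\emptyset$ and that $|\na u|\le\Lambda w$ in $\Omega\cap B_r(Z)$. Then for all $k\ge1$,
\[
|\na^kF|\le C_kr^{1-k}\quad\text{on }\p\Omega\cap B_{cr}(Z),\qquad|\na^kp|\le C_kr^{-k}\sup_{B_r(Z)}p\quad\text{in }\Omega\cap B_{cr}(Z),
\]
where $c$ depends on $d$ and $\Lambda$, and $C_k$ depends also on $k$.
\end{lemm}
\begin{proof}
The function $u$ is monotone in a cone of directions, so $\p\Omega\cap B_r(Z)$ is a Lipschitz graph. The derivative $\p_iF$ is the boundary value of $\p_iu/w$. This is a bounded quotient of two harmonic functions that vanish on $\p\Omega$. The boundary Harnack principle gives a $C^{1,\alpha}$ bound for $F$ \cite{AC}. Its higher order version \cite{DS} states that such a quotient is $C^{k,\alpha}$ in a $C^{k,\alpha}$ domain. This gives the remaining bounds for $F$ by induction. The bounds for $p$ are Schauder estimates.
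\end{proof}

\begin{prop}\label{prop:smooth}
If $f_0\in C^\infty(\T^d)$, then \eqref{Muskat} has a global smooth solution.
\end{prop}
\begin{proof}
This is the periodic version of a result of \cite{AK}. A smooth solution exists on a maximal interval $[0,t_1)$ by \cite{AMS,NP}. Suppose that $t_1<\infty$. By Hopf's lemma, $F-f_0$ has a positive lower bound for $t\in[t_1/2,t_1)$. The slope does not increase, so \eqref{monotone} gives $|\na u|\le(1+\|\na f_0\|_{L^\infty})w$. By Lemma \ref{lemm:reg}, all spatial derivatives of $F$ stay bounded as $t\to t_1$. Since $F$ is monotone in $t$, it converges in $C^\infty(\T^d)$, and the solution can be continued past $t_1$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} F. Abedin and R. W. Schwab, Regularity for a special case of two-phase Hele-Shaw flow via parabolic integro-differential equations, arXiv:2008.01272.

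\bibitem{APW} S. Agrawal, N. Patel and S. Wu, Rigidity of acute angled corners for one phase Muskat interfaces, \emph{Adv. Math.} 412 (2023).

\bibitem{AK} T. Alazard and H. Koch, The Hele-Shaw semi-flow, arXiv:2312.13678.

\bibitem{AMS} T. Alazard, N. Meunier and D. Smets, Lyapunov functions, identities and the Cauchy problem for the Hele-Shaw equation, \emph{Comm. Math. Phys.} 377 (2020).

\bibitem{AC} I. Athanasopoulos and L. A. Caffarelli, A theorem of real analysis and its application to free boundary problems, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem{Baiocchi} C. Baiocchi, Su un problema di frontiera libera connesso a questioni di idraulica, \emph{Ann. Mat. Pura Appl.} 92 (1972).

\bibitem{BW} H. Brezis and S. Wainger, A note on limiting cases of Sobolev embeddings and convolution inequalities, \emph{Comm. Partial Differential Equations} 5 (1980).

\bibitem{C78} L. A. Caffarelli, Some aspects of the one-phase Stefan problem, \emph{Indiana Univ. Math. J.} 27 (1978).

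\bibitem{C98} L. A. Caffarelli, The obstacle problem revisited, \emph{J. Fourier Anal. Appl.} 4 (1998).

\bibitem{CS} L. A. Caffarelli and S. Salsa, \emph{A geometric approach to free boundary problems}, Grad. Stud. Math. 68, Amer. Math. Soc., 2005.

\bibitem{CG} H. A. Chang-Lara and N. Guillen, From the free boundary condition for Hele-Shaw to a fractional parabolic equation, arXiv:1605.07591.

\bibitem{CJK1} S. Choi, D. Jerison and I. Kim, Regularity for the one-phase Hele-Shaw problem from a Lipschitz initial surface, \emph{Amer. J. Math.} 129 (2007), 527--582.

\bibitem{CJK2} S. Choi, D. Jerison and I. Kim, Local regularization of the one-phase Hele-Shaw flow, \emph{Indiana Univ. Math. J.} 58 (2009), 2765--2804.

\bibitem{CK} S. Choi and I. Kim, Waiting time phenomena of the Hele-Shaw and the Stefan problem, \emph{Indiana Univ. Math. J.} 55 (2006).

\bibitem{CKM} C. Collins, I. Kim and S. Munoz, Space-time geometry of Hele-Shaw flow, arXiv:2608.16509.

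\bibitem{DS} D. De Silva and O. Savin, A note on higher regularity boundary Harnack inequality, \emph{Discrete Contin. Dyn. Syst.} 35 (2015).

\bibitem{DGN1} H. Dong, F. Gancedo and H. Q. Nguyen, Global well-posedness for the one-phase Muskat problem, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{DGN2} H. Dong, F. Gancedo and H. Q. Nguyen, Global well-posedness for the one-phase Muskat problem in 3D, arXiv:2308.14230.

\bibitem{EJ} C. M. Elliott and V. Janovsk\'y, A variational inequality approach to Hele-Shaw flow with a moving boundary, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 88 (1981).

\bibitem{KLV} J. R. King, A. A. Lacey and J. L. V\'azquez, Persistence of corners in free boundaries in Hele-Shaw flow, \emph{European J. Appl. Math.} 6 (1995).

\bibitem{NP} H. Q. Nguyen and B. Pausader, A paradifferential approach for well-posedness of the Muskat problem, \emph{Arch. Ration. Mech. Anal.} 237 (2020).

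\bibitem{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of free boundaries in obstacle-type problems}, Grad. Stud. Math. 136, Amer. Math. Soc., 2012.

\bibitem{Sakai} M. Sakai, Small modifications of quadrature domains, \emph{Mem. Amer. Math. Soc.} 206 (2010), no. 969.

\bibitem{STT} R. Schwab, S. Tu and O. Turanova, Well-posedness for viscosity solutions of the one-phase Muskat problem in all dimensions, arXiv:2404.10972.

\bibitem{Zhang} Y. P. Zhang, $C^1$-regularity of the free boundary for Hele-Shaw flow with source and drift, arXiv:2604.26906.

\end{thebibliography}

\end{document}
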